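\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym,esint}

\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Lma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\def\bP{\vec{\Phi}}
\def\ep{\varepsilon}
\def\p{\partial}

\begin{document}
\title{The least conformal volume of tori in $S^n$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it Every torus immersed in a round sphere of any dimension is shown to have conformal volume larger than $8\pi^2/(3\sqrt3)$, the conformal volume of the round cylinder. The constant is optimal, already in $S^3$ : it is the limit of the conformal volume along every degenerating sequence of conformal classes. The proof attaches to the torus a closed curve in hyperbolic space which bounds from below the areas of all its M\"obius images, and then establishes a sharp inequality for such curves.}
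\medskip

\noindent{\bf Math. Class. 53A31, 49Q10, 53C42, 30C62}

\section{Introduction}

P.~Li and S.T.~Yau \cite{LY} defined the {\it conformal volume} of an immersion $\bP$ of a closed surface into $S^n$ to be the supremum of the areas of its M\"obius images,
\[
V_c(\bP):=\sup_{\Psi\in G(S^n)}A(\Psi\circ\bP)\quad.
\]
It is a lower bound for the Willmore energy of $\bP$, and $2V_c(\bP)$ is an upper bound for $\lambda_1(g)\,\mathrm{Area}(g)$ in the conformal class of $\bP$. Its least value is $4\pi$ for spheres and $6\pi$ for projective planes. In this paper we compute its infimum for tori.

Each complex torus is isomorphic to $T_\tau:=\C/2\pi(\Z+\tau\Z)$ for some
\[
\tau=a+ib\ ,\qquad |a|\le 1/2\ ,\qquad |\tau|\ge1\ ,\qquad b>0\quad.
\]
By a {\it weak immersion} of $T_\tau$ we mean a conformal map $\bP\in W^{1,\infty}\cap W^{2,2}(T_\tau,S^n)$ with $|\nabla\bP|$ bounded away from zero. This is the class used by T.~Rivi\`ere in \cite{Ri}, written in a conformal parametrization, and it contains all smooth immersions. We denote by $V_c(n,\tau)$ the infimum of $V_c$ in this class. The results below also hold if the infimum is taken over smooth immersions, or over branched ones as in \cite{LY}, since a branch point forces $V_c\ge8\pi$.

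Li and Yau obtained $V_c\ge2\pi^2$ for $b\le1$, and with it the Willmore conjecture in these classes. Set $B:=b^2+a^2-|a|$. S.~Montiel and A.~Ros \cite{MR} proved
\be\label{MR}
V_c(n,\tau)\ge\frac{4\pi^2\,b}{1+B}
\ee
and found rectangular tori with conformal volume below $2\pi^2$. The Willmore conjecture was later settled by other means, in $S^3$ by F.C.~Marques and A.~Neves \cite{MN} and in $S^n$ by R.~Ni and P.~Wang \cite{NW}. For $n\ge5$, or for $n\ge3$ if $a=0$, R.~Bryant \cite{Br} showed that (\ref{MR}) is an equality when $B\le2$ and that
\be\label{Bry}
V_c(n,\tau)\le\frac{8\pi^2}{3\sqrt3}\ \frac{b\,\sqrt{1+B}}{B}\qquad\mbox{when }B>2\quad.
\ee
For long tori these bounds are far apart. The right hand side of (\ref{MR}) tends to $0$. The best bound that the first eigenvalue can give is larger than $4\pi$, by R.~Petrides \cite{Pe}, but it tends to $4\pi$ as $b\to\infty$, by A.~Girouard \cite{Gi}. The infimum of the conformal volume over all conformal classes, an invariant studied by P.~Jammes \cite{Ja}, is thus placed by these works between $4\pi\simeq12.57$ and $8\pi^2/(3\sqrt3)\simeq15.20$. Our main result is that it equals the second number.

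\begin{Th}\label{th-1}
There is an absolute constant $C$ such that, for all $n\ge3$ and all $\tau$, every weak immersion $\bP$ of $T_\tau$ into $S^n$ satisfies
\be\label{main}
V_c(\bP)\ge\frac{8\pi^2}{3\sqrt3}+e^{-Cb}\quad.
\ee
Moreover, uniformly in $a$ and in $n\ge3$,
\be\label{limit}
\lim_{b\to\infty}V_c(n,\tau)=\frac{8\pi^2}{3\sqrt3}\quad.
\ee
\hfill$\Box$
\end{Th}

So, in contrast with the Willmore energy, the conformal volume has no minimizer among tori, and a sequence of conformal classes is minimizing exactly when it degenerates. Bryant's bound (\ref{Bry}) is asymptotically sharp, while the eigenvalue inequality of Li and Yau loses the factor $2\pi/(3\sqrt3)$ in the limit. In \cite{Ri} a minimizer is expected in each conformal class for which $V_c(3,\tau)>4\pi$. By (\ref{main}) this condition holds in all classes with a uniform gap. We do not decide the existence question in a fixed class, nor whether (\ref{Bry}) is an equality for finite $b$, and our argument does not cover surfaces of higher genus.

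Theorem~\ref{th-1} rests on two results. Up to isometries, the M\"obius transformations of $S^n$ form a family $\Psi_q$ indexed by the points $q$ of the hyperbolic space $(\Hy^{n+1},d)$, see (\ref{psi}). The first result is a symmetrization principle which is valid for all $q$ at once.

\begin{Th}\label{th-2}
Let $\bP$ be a weak immersion of $T_\tau$ into $S^n$ with $V_c(\bP)<4\pi^2b$. There exist $L\ge2\pi b/3$ and a $1$-Lipschitz curve $\gamma:\R/L\Z\to\Hy^{n+1}$, of length at most $\sqrt{6\pi bL}$, such that
\be\label{dom}
\forall\,q\in\Hy^{n+1}\qquad A(\Psi_q\circ\bP)\ge2\pi\int_0^L\frac{ds}{\cosh^2d(q,\gamma(s))}\quad.
\ee
\hfill$\Box$
\end{Th}

For a unit speed curve, the right hand side of (\ref{dom}) is the area of a M\"obius image of the torus of revolution with profile $\gamma$. The description of tori of revolution by hyperbolic curves is classical, see J.~Langer and D.~Singer \cite{LS}. The closest construction we know for general tori is that of \cite{NW}, where the Willmore energy is estimated through the euclidean centres of mass of parallel closed geodesics of $T_\tau$, in one M\"obius normalization. Here $\gamma$ is made of the conformal barycenters, in the sense of \cite{He} and \cite{DE}, of a family of loops. These loops are not straight. They solve a nonlinear Beltrami equation which is designed to control the speed of the barycenter.

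The second result is the corresponding sharp inequality for curves.

\begin{Th}\label{th-3}
Let $L\ge\pi$ and let $\gamma:\R/L\Z\to\Hy^{n+1}$ be $1$-Lipschitz. Then
\[
\sup_{q\in\Hy^{n+1}}\int_0^L\frac{ds}{\cosh^2d(q,\gamma(s))}\ge\frac{4\pi}{3\sqrt3}+e^{-4L}\quad.
\]
\hfill$\Box$
\end{Th}

The number $4\pi/(3\sqrt3)$ is the value of the supremum for a horocycle, which is the profile of the round cylinder. In the proof we place a test point $q$ next to each point of $\gamma$ and compare $\gamma$ with a horocycle. The error has no sign at a given point, but a suitable weighted average of it along $\gamma$ does.

Section 2 contains the construction of the loops and the proof of theorem~\ref{th-2}. Theorem~\ref{th-3} is proved in section 3. Section 4 gives the upper bound by means of thin tubes, and theorem~\ref{th-1} is deduced in section 5. Two technical lemmas are proved in the appendix.

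\section{The curve of barycenters of a weak immersion.}

\subsection{Preliminaries : M\"obius transformations and barycenters.}

The symbol $\fint$ denotes a mean value. On $\R^{n+2}$ let $\langle x,y\rangle:=x_0y_0-\sum_{j\ge1}x_jy_j$ and
\[
\Hy=\Hy^{n+1}:=\{q\ ;\ \langle q,q\rangle=1,\ q_0>0\}\ ,\qquad\cosh d(q,q')=\langle q,q'\rangle\quad.
\]
The tangent space $T_q\Hy=q^\perp$ carries the scalar product $v\cdot v':=-\langle v,v'\rangle$. The map
\be\label{psi}
\Psi_q(x):=\frac{(1,x)}{\langle q,(1,x)\rangle}-q
\ee
is a conformal diffeomorphism from $S^n$ onto the unit sphere of $T_q\Hy$, and it multiplies lengths by $\langle q,(1,x)\rangle^{-1}$. Every M\"obius transformation is some $\Psi_q$ followed by an isometry. We write $\bP^q:=\Psi_q\circ\bP$, so that $V_c(\bP)=\sup_qA(\bP^q)$. Given $o,q\in\Hy$ we have $q=\cosh d(q,o)\,(o+v)$ with $v\in T_o\Hy$, $|v|<1$, and
\be\label{change}
|\nabla\bP^q|=\frac{|\nabla\bP^o|}{\cosh d(q,o)\,(1-v\cdot\bP^o)}\quad.
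\ee

A probability measure $\nu$ on $S^n$ without atoms has a unique {\it barycenter}, that is a point $q\in\Hy$ with $\int\Psi_q\,d\nu=0$, and it depends continuously on $\nu$ for the weak topology (see \cite{He}, \cite{DE}, \cite{La}). The derivative of $\Psi_q$ in the direction $v\in T_q\Hy$ is $(v\cdot\Psi_q)(q+\Psi_q)-v$. At the barycenter this gives
\be\label{deriv}
\p_v\int\Psi_q\,d\nu=-(I-M)\,v\ ,\qquad Mv:=\int(v\cdot\Psi_q)\,\Psi_q\ d\nu\quad.
\ee
The operator $I-M$ is invertible because $\nu$ is not carried by two points.

A weak immersion is locally injective. Indeed, suppose $\bP(z_k)=\bP(z'_k)$ with $0<r_k:=|z_k-z_k'|\to0$. The maps $r_k^{-1}(\bP(z_k+r_k\,\cdot)-\bP(z_k))$ are uniformly Lipschitz and their Hessians tend to $0$ in $L^2_{loc}$. A subsequence converges locally uniformly and in $W^{1,2}_{loc}$ to a nonzero conformal linear map vanishing on a unit vector, which is absurd. Thus the fibres of $\bP$ are finite, and $\bP$ sends measures without atoms to measures without atoms.

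Let $\T:=(\R/2\pi\Z)^2$ with coordinates $(\theta,t)$. A quasiconformal homeomorphism $Z:\R^2\to\C$ is called {\it admissible} if
\[
Z(0,0)=0\ ,\quad Z(\theta+2\pi,t)=Z(\theta,t)+2\pi\ ,\quad Z(\theta,t+2\pi)=Z(\theta,t)+2\pi\tau\quad.
\]
It induces a homeomorphism from $\T$ to $T_\tau$. We use the standard facts on quasiconformal maps \cite{Ah} : $Z$ and $Z^{-1}$ are in $W^{1,2}_{loc}$ and preserve null sets, normalized maps of bounded dilatation form a compact family, and the normalized solution of a Beltrami equation exists and depends continuously on the coefficient.

For admissible $Z$ and $q\in\Hy$, the flux of $\nabla\bP^q$ through the loop $Z(\cdot,t)$ is
\be\label{flux}
\xi(Z,q,t):=\fint d\bP^q(i\,Z_\theta)\ d\theta\ \in T_q\Hy\quad.
\ee
By lemma~\ref{lm-flux} this expression, defined for almost every $t$, has a representative which is continuous in $(Z,q,t)$, and
\be\label{osc}
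|\xi(Z,q,t)-\xi(Z,q,t')|\le C_{\bP}
\ee
with a constant depending only on $\bP$. We let $\gamma(t)$ be the barycenter of the image of $d\theta/2\pi$ by $\bP\circ Z(\cdot,t)$, and we set
\[
u(\theta,t):=\bP^{\gamma(t)}(Z(\theta,t))\ ,\qquad\xi(t):=\xi(Z,\gamma(t),t)\quad.
\]
Then $|u|=1$ and $\fint u\,d\theta=0$. The continuous maps $\gamma$, $u$, $\xi$ depend continuously on $Z$ for uniform convergence.

\subsection{A weighted inequality for balanced loops.}

\begin{Lm}\label{lm-loop}
Let $u\in W^{1,2}(\R/2\pi\Z,S^n)$ satisfy $\fint u=0$ and let $\ell:=\fint|u'|$. For all $v\in\R^{n+1}$ with $|v|<1$,
\[
E:=\fint\frac{|u'|^2}{(1-v\cdot u)^2}\ge\max\Big\{\ell\,,\ \frac{1+\ell^2}{3}\Big\}\quad.
\]
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-loop}.} Regard $u$ as a map into $\R^{n+1}\times\{0\}\subset\R^{n+2}$. Let $e:=(v,\sqrt{1-|v|^2})$ and $f:=1-e\cdot u=1-v\cdot u$. The stereographic projection $x:=(u-(e\cdot u)e)/f$ satisfies
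\[
|x'|=\frac{|u'|}{f}\ ,\qquad|x|^2=\frac{2-f}{f}\ ,\qquad\fint f\,x=0\ ,\qquad\fint f=1\quad.
\]
Hence $\fint x=\fint(1-f)\,x$, and Wirtinger's inequality gives
\[
E\ge\fint|x|^2-\Big|\fint(1-f)\,x\Big|^2\ge\fint\big(1-(1-f)^2\big)|x|^2=\fint(2-f)^2=\fint f^2\quad.
\]
We have $\fint f^2=1+\fint(v\cdot u)^2\in[1,2]$. So $E\ge1$ and, by Cauchy--Schwarz, $\ell^2\le E\fint f^2\le\min\{E^2,2E\}$.\hfill$\Box$

\subsection{Construction of the loops.}

For the straight loops of $T_\tau$ the velocity of the barycenter is $b\,(I-M)^{-1}\xi$, whereas lemma~\ref{lm-loop} only controls $|\xi|$. We shear the loops so as to cancel the factor $(I-M)^{-1}$.

\begin{Lm}\label{lm-fol}
Assume $V_c(\bP)<4\pi^2b$. There exist an admissible $Z$, numbers $\alpha\in\R$, $\beta\in(0,b]$ and a function $\kappa\in C^0(\T,\R)$ such that
\be\label{system}
Z_t=(\alpha+i\beta+\beta\kappa)\,Z_\theta\ ,\qquad\kappa_\theta=\xi\cdot u\ ,\qquad\fint\kappa\,d\theta=0
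\ee
and
\be\label{modulus}
b\le\beta\,\Big(1+\fint_\T\kappa^2\Big)\quad.
\ee
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-fol}.} The assumption allows us to fix $K$ so large that
\be\label{K}
C_{\bP}+\Big(\frac{V_c(\bP)}{4\pi^2b}\,(1+K^2)\Big)^{1/2}\le K\quad.
\ee
Let $\mathcal C\subset\C\times C^0(\T,\R)$ be the closed, bounded and convex set of pairs $(\alpha+i\beta,\kappa)$ such that
\[
|\alpha-a|\le bK^2\ ,\qquad\frac{b}{1+K^2}\le\beta\le b\ ,
\]
and such that each $\kappa(\cdot,t)$ is $K$-Lipschitz with mean zero. We define a map from $\mathcal C$ to itself.

On $\mathcal C$ the coefficient $\alpha+i\beta+\beta\kappa$ stays in a fixed compact subset of the upper half plane. Hence the Beltrami equation
\[
W_t=(\alpha+i\beta+\beta\kappa)\,W_\theta\ ,\qquad W(0,0)=0\ ,\quad W(2\pi,0)=2\pi
\]
has a unique quasiconformal solution $W:\R^2\to\C$, of uniformly bounded dilatation. It conjugates the periods of $\kappa$ to conformal automorphisms of $\C$ without fixed points, that is to translations. So $W(\theta+2\pi,t)=W+2\pi$ and $W(\theta,t+2\pi)=W+2\pi\tau'$ for some $\tau'\in\C$. The mean values on $\T$ of $W_\theta$, of $W_t$ and of the Jacobian $\beta|W_\theta|^2$ are $1$, $\tau'$ and $\Im\tau'$. Setting
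\[
\omega:=\fint_\T\kappa\,(W_\theta-1)\ ,\qquad\delta:=\fint_\T|W_\theta-1|^2\ ,
\]
we obtain
\be\label{tau'}
\tau'=\alpha+i\beta+\beta\omega\ ,\qquad\Im\tau'=\beta\,(1+\delta)\quad.
\ee
Thus $\delta=\Im\omega\le|\omega|\le(\delta\fint\kappa^2)^{1/2}$. Together with Wirtinger's inequality this yields
\be\label{omega}
\delta\le|\omega|\le\fint_\T\kappa^2\le K^2\quad.
\ee
Let $Z$ be $W$ followed by the $\R$-linear map sending $(1,\tau')$ to $(1,\tau)$. By (\ref{tau'}) and (\ref{omega}), $\tau'$ stays in a compact subset of the upper half plane, so $Z$ lies in a fixed compact family of admissible maps. With $u$ and $\xi$ associated to this $Z$, define
\[
\alpha^*+i\beta^*:=\tau-\frac{b\,\omega}{1+\delta}\ ,\qquad\kappa^*_\theta:=\frac{K\ \xi\cdot u}{\max\{K,|\xi|\}}\ ,\qquad\fint\kappa^*\,d\theta=0\quad.
\]
The function $\kappa^*$ is periodic because $\fint u\,d\theta=0$. We have $\beta^*=b/(1+\delta)$, and (\ref{omega}) shows that $(\alpha^*+i\beta^*,\kappa^*)\in\mathcal C$. The quantities $W$, $\tau'$, $Z$ and, by (\ref{tau'}), $\omega$ and $\delta$ are continuous on $\mathcal C$, and $\kappa^*$ is a continuous function of $Z$. Our map is therefore continuous with relatively compact image. By Schauder's theorem it has a fixed point.

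At the fixed point $\beta=b/(1+\delta)$, which gives (\ref{modulus}). Then $\tau'=\tau$ by (\ref{tau'}), so $Z=W$. It remains to prove $|\xi|\le K$. Since $\bP^q$ is conformal and the Jacobian of $Z$ is $\beta|Z_\theta|^2$,
\be\label{area}
A(\bP^q)=\beta\int_\T|\p_\theta(\bP^q\circ Z)|^2\ d\theta\,dt\ ,\qquad|\xi(Z,q,t)|\le\fint|\p_\theta(\bP^q\circ Z)|\ d\theta
\ee
for almost every $t$ and all $q$. For each fixed $q$ it follows that
\[
\min_t|\xi(Z,q,t)|^2\le\frac{V_c(\bP)}{4\pi^2\beta}\le\frac{V_c(\bP)}{4\pi^2b}\,(1+K^2)\quad.
\]
By (\ref{osc}) and (\ref{K}) we get $|\xi(Z,q,t)|\le K$ for all $q$ and $t$, in particular for $q=\gamma(t)$.\hfill$\Box$

\subsection{Proof of theorem~\ref{th-2}.}

Take $Z$ from lemma~\ref{lm-fol}. Since $\bP\circ Z\in W^{1,2}(\T)$, the function $G(q,t):=\fint\bP^q\circ Z\,d\theta$ is absolutely continuous in $t$, locally uniformly in $q$. Its $q$-derivative is continuous, and by (\ref{deriv}) it is injective at $(\gamma(t),t)$. The identity $G(\gamma(t),t)=0$ then shows that $\gamma$ is absolutely continuous, and it can be differentiated at almost every $t$. By (\ref{system}), for fixed $q$,
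\[
\p_t(\bP^q\circ Z)=(\alpha+\beta\kappa)\ \p_\theta(\bP^q\circ Z)+\beta\ d\bP^q(i\,Z_\theta)\quad.
\]
With $Mv=\fint(v\cdot u)\,u\,d\theta$ we deduce
\[
(I-M)\,\gamma'=\beta\,\xi+\beta\fint\kappa\,u_\theta\,d\theta=\beta\,\xi-\beta\fint(\xi\cdot u)\,u\,d\theta=\beta\,(I-M)\,\xi\quad.
\]
Hence $\gamma'=\beta\,\xi$. Let $\ell(t):=\fint|u_\theta|\,d\theta$ and $m:=\max\{\ell,(1+\ell^2)/3\}$. By (\ref{area}) we have $|\xi|\le\ell$, so $|\gamma'|\le\beta\ell\le\beta m$. Combining (\ref{area}), (\ref{change}) for $o=\gamma(t)$ and lemma~\ref{lm-loop}, we find for all $q$
\[
A(\bP^q)\ge2\pi\int_0^{2\pi}\frac{\beta\,m(t)\ dt}{\cosh^2d(q,\gamma(t))}\quad.
\]
In particular $L:=\beta\int_0^{2\pi}m\,dt$ is finite. In the parameter $s$ given by $ds=\beta m\,dt$, the curve $\gamma$ is $1$-Lipschitz and (\ref{dom}) holds. Wirtinger's inequality gives $\fint\kappa^2d\theta\le|\xi|^2\le\ell^2$, so by (\ref{modulus})
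\[
2\pi b\le\beta\int_0^{2\pi}(1+\ell^2)\,dt\le3L\quad.
\]
Finally the length of $\gamma$ is at most $\beta\int\ell\,dt\le(2\pi\beta)^{1/2}(\beta\int\ell^2dt)^{1/2}\le\sqrt{6\pi bL}$.\hfill$\Box$

\section{A sharp inequality for closed curves in hyperbolic space.}

In this section
\[
\Lambda_0:=\frac{4\pi}{3\sqrt3}=2.41839\ldots\ ,\qquad N(\sigma):=3+\sigma^2\ ,\qquad\chi(\sigma):=\frac{\sigma^2-1}{\sigma^2+3}\ ,
\]
\be\label{coeff}
\chi_-:=\max\{-\chi,0\}\ ,\qquad\lambda:=2\chi-\chi^2-2\chi_-\ ,\qquad\mu:=\frac{18-2\sigma^2}{N^2}\quad.
\ee
Note that $\int_0^\infty2N^{-2}d\sigma=\Lambda_0/8$.

\subsection{Comparison of an arc with a horocycle.}

The next lemma concerns a unit speed arc of the hyperbolic upper half plane which starts at $(0,1)$. With its notation, $8z^2$ is $\cosh^{-2}$ of the distance to $(0,\sqrt2)$.

\begin{Lm}\label{lm-arc}
Let $R\ge11/5$ and let $x$ and $y>0$ be Lipschitz functions on $[0,R]$ with
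\[
x'^2+y'^2=y^2\ ,\qquad x(0)=0\ ,\qquad y(0)=1\ ,\qquad x(R)>0\quad.
\]
Set $w:=(x^2+y^2+2)^{-1}$, $z:=y\,w$ and $\Theta:=2\chi\,w\,(z-w)+2\chi_-\,(z-w)^2$. Then
\[
\int_0^R2z^2\,d\sigma\ge\frac{\Lambda_0}{8}+\int_0^R\Theta\,d\sigma-\frac{4}{5\,x(R)^3}\quad.
\]
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-arc}.} Let $c:=(xw,z,\sqrt2\,w)$ be the image of $(x,y,\sqrt2)$ by the inversion of $\R^3$. Then $|c|^2=w$ and $|c'|=z$. Expanding the square, we see that $2z^2-\Theta$ equals
\[
\mathcal L(c):=|c'|^2+\big(z-\chi\,(z-w)\big)^2+\lambda\,(z-w)^2-\mu\,(|c|^2-w)\quad.
\]
We regard $\mathcal L$ as a Lagrangian of degree two for arbitrary curves $c=(c_1,z,\sqrt2\,w)$ in $\R^3$. The horocycle $(x,y)=(\sigma,1)$ corresponds to $\bar c:=(\sigma,1,\sqrt2)/N$. We have $\bar c(0)=c(0)$ and $\mathcal L(\bar c)=2N^{-2}$. The curve $\bar c$ solves the Euler--Lagrange equations of $\mathcal L$, which for the variables $c_1$, $z$, $w$ reduce to the identities
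\[
\Big(\frac\sigma N\Big)''+\frac{\mu\,\sigma}{N}=0\ ,\qquad\Big(\frac1N\Big)''+\frac\mu N=\frac{1-\chi}{N}\ ,\qquad4\Big(\frac1N\Big)''+\frac{4\mu}{N}=\frac{2\chi}{N}+\mu\quad.
\]
Let $\delta:=c-\bar c$ and let $e$ be the unit vector $(0,\sqrt2,-1)/\sqrt3$, so that $(z-w)^2=\frac32(e\cdot\delta)^2$. We expand $\mathcal L$ around $\bar c$, integrate the linear part by parts, and drop from the quadratic part the square coming from the second term of $\mathcal L$. This gives
\[
\int_0^R\mathcal L(c)\ge\int_0^R\frac{2}{N^2}+2\,\bar c\,'(R)\cdot\delta(R)+\int_0^R\Big(|\delta'|^2-\mu\,|\delta|^2+\frac32\,\lambda\,(e\cdot\delta)^2\Big)\quad.
\]
We apply lemma~\ref{lm-hardy} to the components of $\delta$ in an orthonormal basis containing $e$. The last integral is then at least $\varphi(R)\,|\delta(R)|^2$, where $\varphi:=(3-\sigma^2)/(\sigma N)$. Since $\bar c\,'=\varphi\,\bar c-(0,1,\sqrt2)/(\sigma N)$ and $|c|^2-|\bar c|^2=w-1/N$,
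\[
2\,\bar c\,'\cdot\delta+\varphi\,|\delta|^2=\varphi\Big(w-\frac1N\Big)-\frac{2}{\sigma N}\Big(z+2w-\frac3N\Big)=\frac{1-(1+\sigma^2)\,w-2z}{\sigma N}\quad.
\]
Put $P:=1+R^2$ and $T:=R\,N(R)$. We have $\int_R^\infty2N^{-2}\le2/(3T)$, because the derivative of $-2/(3\sigma N)$ is $2(1+\sigma^{-2})N^{-2}$. Therefore
\be\label{bdry}
\int_0^R(2z^2-\Theta)\ge\frac{\Lambda_0}{8}-\frac1T\Big(P\,w(R)+2z(R)-\frac13\Big)\quad.
\ee
From now on $x,y,z,w$ are evaluated at $R$. The inequality $2y\le Py^2/(x^2+2)+(x^2+2)/P$ gives $Pw+2z\le P/x^2+1/P$. With $k:=1-3/P>0$, the lemma follows from (\ref{bdry}) once we know
\be\label{amgm}
\frac{P}{x^2}\le\frac{2T}{5x^3}+\frac{2T}{5x^3}+\frac k3\quad.
\ee
By the arithmetic-geometric mean inequality the right hand side is at least $(36\,T^2k/25)^{1/3}/x^2$. Since $P\ge5.84$,
\[
\frac{T^2k}{P^3}=1-\frac{9R^4+22R^2+1}{P^4}\ge1-\frac{10}{P^2}\ge\frac{25}{36}\ ,
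\]
and (\ref{amgm}) is proved.\hfill$\Box$

\subsection{Proof of theorem~\ref{th-3}.}

Let $\Lambda$ be the supremum in the statement. Since $2.42>\Lambda_0+e^{-4\pi}$, we may assume $\Lambda\le2.42$.

For a base point $o\in\Hy$ set
\[
y:=\frac{1}{\langle o,\gamma\rangle}\in(0,1]\ ,\qquad p:=y\,\gamma-o\in T_o\Hy\ ,\qquad x(s):=\int_0^s\sqrt{y^2-y'^2}\quad.
\]
We have $|p|^2=1-y^2$ and $|p'|^2+y'^2=y^2|\gamma'|^2\le y^2$. Moreover $|y'|\le y\sqrt{1-y^2}$, as $1/y=\cosh d(o,\gamma)$. Thus
\be\label{basic}
|p'|\le x'\ ,\qquad y^2\le x'\le y\le1\ ,\qquad\int_0^Ly^2\,ds\le\Lambda\quad.
\ee
The vector $p(s)$ points from $o$ towards $\gamma(s)$. So $o\mapsto\int_0^Lp\,ds$ and $o\mapsto\int_0^Lp\,x'\,ds$ are continuous vector fields on $\Hy$ which point inwards on the boundary of a large ball. Each of them has a zero.

\medskip
\noindent{\bf Step 1 : $L>4\pi$.} Choose $o$ with $\int p\,ds=0$. Wirtinger's inequality gives $L-\int y^2\le(L/2\pi)^2\int y^2$. If $\pi\le L\le4\pi$ we get
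\[
\Lambda\ge\frac{L}{1+(L/2\pi)^2}\ge\frac{4\pi}{5}>2.42\ ,
\]
which is excluded. Hence $L>4\pi$ and, for every base point,
\be\label{small}
\fint y^2\,ds<\frac{2.42}{4\pi}<0.44^2\quad.
\ee

For the rest of the proof we fix $o$ with $\int p\,x'\,ds=0$. Then $o$ lies in the closed convex hull of $\gamma$, so $d(o,\gamma(s))\le L/2$ and $1/y\le e^{L/2}$.

\medskip
\noindent{\bf Step 2 : $X:=x(L)>22/5$.} As a function of $x\in\R/X\Z$, the map $p$ is $1$-Lipschitz with mean zero. Hence $|p|\le X/4$. Since $\min y<0.44$, this gives $X>3.5$. Wirtinger's inequality and (\ref{basic}) also give
\be\label{wirt}
X-\frac{X^3}{4\pi^2}\le\int y^2\,dx\le\int_0^Ly^3\,ds\quad.
\ee
If $\max y\le0.9$, the last integral is at most $0.9\,\Lambda<2.24$. Otherwise $y$ crosses the interval $[0.44,0.9]$ twice. As $|y'|\le y$, we then have
\[
\int_0^L(y^2-y^3)\,ds\ge2\int_{0.44}^{0.9}y\,(1-y)\,dy>0.187\ ,
\]
and again $\int y^3ds<2.24$. The left hand side of (\ref{wirt}) is a concave function of $X>0$ which exceeds $2.24$ both at $X=3.5$ and at $X=4.4$. Therefore $X>4.4$.

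\medskip
\noindent{\bf Step 3 : one test point for each point of the curve.} Fix $t\in\R$ and let $Q:=2\gamma(t)+y(t)\,o$. Then $\langle Q,Q\rangle=8+y(t)^2$ and
\[
\langle Q,\gamma(s)\rangle=\frac{|p(s)-p(t)|^2+y(s)^2+2y(t)^2}{y(t)\,y(s)}\le\frac{D(t,s)}{y(t)\,y(s)}\ ,
\]
where
\[
D(t,s):=(x(s)-x(t))^2+y(s)^2+2y(t)^2\quad.
\]
By step 2 the interval $I_t:=\{s\in\R\,;\ |x(s)-x(t)|\le11/5\}$ is shorter than $L$. Using the point $q=Q/\sqrt{\langle Q,Q\rangle}$ in the definition of $\Lambda$, we obtain
\[
\frac{\Lambda}{8+y(t)^2}\ge\int_{I_t}\frac{y(t)^2\,y(s)^2}{D(t,s)^2}\ ds\quad.
\]
On each side of $t$ we apply lemma~\ref{lm-arc} to the arc
\[
\sigma\longmapsto\frac{1}{y(t)}\,\big(|x(t\pm\sigma)-x(t)|\,,\ y(t\pm\sigma)\big)\ ,
\]
up to the end point of $I_t$. The condition $R\ge11/5$ holds because $x'\le1$. The sum of the two inequalities reads
\be\label{point}
\frac{2\Lambda}{8+y(t)^2}\ge\frac{\Lambda_0}{4}+y(t)^3\int_{I_t}J(t,s)\,ds-\frac85\Big(\frac{5}{11}\Big)^3y(t)^3\ ,
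\ee
where, $\chi$ and $\chi_-$ being evaluated at $|s-t|$,
\[
J(t,s):=\frac{2}{D(t,s)^2}\left[\chi\,\big(y(s)-y(t)\big)+\chi_-\,\frac{(y(s)-y(t))^2}{y(t)}\right]\quad.
\]

\medskip
\noindent{\bf Step 4 : $J(t,s)+J(s,t)\ge0$.} By symmetry we may assume $\eta:=y(s)/y(t)\ge1$. Let $r:=D(s,t)/D(t,s)$. Then
\[
1\le r\le\frac{1+2\eta^2}{2+\eta^2}\le\eta
\]
and
\[
J(t,s)+J(s,t)=\frac{2\,(y(s)-y(t))}{D(s,t)^2}\,\Big[\chi\,(r^2-1)+\chi_-\,(\eta-1)\,(r^2+\eta^{-1})\Big]\quad.
\]
If $\chi\ge0$ the claim is clear. If $\chi<0$ it follows from
\[
\frac{r^2-1}{r^2+\eta^{-1}}\le\frac{\eta^2-1}{\eta^2+\eta^{-1}}=\frac{\eta\,(\eta-1)}{\eta^2-\eta+1}\le\eta-1\quad.
\]

\medskip
\noindent{\bf Step 5 : averaging.} The relation $s\in I_t$ is symmetric in $(t,s)$. Both this relation and $J$ are invariant under $(t,s)\mapsto(t+L,s+L)$. So step 4 gives $\int_0^L\int_{I_t}J\,ds\,dt\ge0$. We also have
\[
\frac{\Lambda_0}{4}-\frac{2\Lambda_0}{8+y^2}=\frac{\Lambda_0\,y^2}{4\,(8+y^2)}\ge\frac{\Lambda_0\,y^2}{36}\ ,
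\]
and $\fint y^{-1}>1/0.44$ by (\ref{small}) and Jensen's inequality. Dividing (\ref{point}) by $y(t)^3$ and taking the mean in $t$, we arrive at
\[
(\Lambda-\Lambda_0)\fint\frac{2\ dt}{y^3\,(8+y^2)}\ge\frac{\Lambda_0}{36\times0.44}-\frac85\Big(\frac5{11}\Big)^3>0.1526-0.1503>\frac1{500}\quad.
\]
The mean on the left is at most $e^{3L/2}/4$. Hence $\Lambda-\Lambda_0\ge e^{-3L/2}/125\ge e^{-4L}$.\hfill$\Box$

\section{Thin tubes in a prescribed conformal class.}

Through stereographic projection, the conformal volume of a surface $\Sigma\subset\R^3$ is
\be\label{eucl}
V_c(\Sigma)=\sup_{p\in\R^3,\ r>0}\ \int_\Sigma\frac{4r^2}{(r^2+|x-p|^2)^2}\ d\mathcal H^2(x)\quad.
\ee

\begin{Lm}\label{lm-tube}
One has $\limsup_{b\to\infty}V_c(3,\tau)\le8\pi^2/(3\sqrt3)$, uniformly in $|a|\le1/2$. The competitors can be taken to be smooth embeddings.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-tube}.} Consider first a cylinder of radius $1$. If $p$ is at distance $\rho$ from the axis, the integral in (\ref{eucl}) equals $4\pi^2r^2\fint D^{-3/2}d\theta$, where $D:=P-2\rho\cos\theta$ and $P:=1+r^2+\rho^2$. With $\Delta:=P^2-4\rho^2=(P-2)^2+4r^2$ we have $\fint D^{-1}=\Delta^{-1/2}$ and $\fint D^{-2}=P\Delta^{-3/2}$. By Cauchy--Schwarz, and since $r^2\le P-1$,
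\[
r^2\fint D^{-3/2}\le\frac{r^2\sqrt P}{(P-2)^2+4r^2}\le\frac{P-1}{P^{3/2}}\le\frac{2}{3\sqrt3}\ ,
\]
with equality for $\rho=0$, $r^2=2$. So round cylinders have conformal volume $8\pi^2/(3\sqrt3)$.

A smooth embedded unit speed curve $\Gamma:\R/2\pi\Z\to\R^3$ has a periodic orthonormal normal frame $(e_1,e_2)$ whose twist $\alpha:=e_1'\cdot e_2$ is constant. Along an isotopy of such framed curves, the sum of $\alpha$ and of the writhe of $\Gamma$ is a linking number and does not change \cite{Fu}. Unknotted curves can have arbitrarily large writhe of either sign. Hence there is a smooth family of such framed curves, indexed by $j\in[0,1]$, with $\alpha(0)\le-1$ and $\alpha(1)\ge1$. All estimates below are uniform in $j$.

Let $\Sigma_{j,\ep}$ be the tube $\Gamma(t)+\ep\,\vec n$, where $\vec n:=\cos\theta\,e_1+\sin\theta\,e_2$. For small $\ep$ it is embedded, and its metric is
\[
\ep^2\,\big|d\theta+(\alpha+ih/\ep)\,dt\big|^2\ ,\qquad h:=1-\ep\,\Gamma''\cdot\vec n\quad.
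\]
Its modulus $\tau(j,\ep)$ is found, as in the proof of lemma~\ref{lm-fol}, from the normalized solution of $W_t=(\alpha+ih/\ep)W_\theta$, and it is continuous in $(j,\ep)$. Since $\fint h=1$, the mean value of $W_t$ is
\[
\tau(j,\ep)=\alpha+\frac i\ep\,(1+\omega)\ ,\qquad\omega:=\fint_\T(h-1)(W_\theta-1)\quad.
\]
The mean value of the Jacobian gives $1+\Re\omega=\fint h|W_\theta|^2$, that is $\fint h\,|W_\theta-1|^2=-\Re\omega$. As $h-1=O(\ep)$, Cauchy--Schwarz yields $\omega=O(\ep^2)$. Thus $\tau(j,\ep)=\alpha(j)+i/\ep+O(\ep)$. We apply the Poincar\'e--Miranda theorem on the rectangle $(j,1/\ep)\in[0,1]\times[b-1,b+1]$. It shows that for $b$ large and $|a|\le1/2$, the torus $T_\tau$ is conformally equivalent to some $\Sigma_{j,\ep}$ with $|1/\ep-b|\le1$.

Finally let $\ep_k\to0$, let $j_k$, $p_k$, $r_k$ be arbitrary, and set $\Sigma_k:=(\Sigma_{j_k,\ep_k}-p_k)/r_k$. The area of $\Sigma_k$ in a ball of radius $R$ is at most $C\min\{R^2,R\,\ep_k/r_k\}$. In particular the tails of $\int_{\Sigma_k}4(1+|x|^2)^{-2}$ are uniformly small. Along a subsequence $\ep_k/r_k$ has a limit in $[0,\infty]$, and the area measures of $\Sigma_k$ converge to zero, or to that of one round cylinder, or to that of one plane. The limit of the integrals is then at most $\max\{4\pi,8\pi^2/(3\sqrt3)\}$, and the lemma follows from (\ref{eucl}).\hfill$\Box$

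\section{Proof of theorem~\ref{th-1}.}

Let $\bP$ be a weak immersion of $T_\tau$. Since $5\pi-8\pi^2/(3\sqrt3)>1/2$ and $b\ge\sqrt3/2$, inequality (\ref{main}) holds for every $C\ge1$ when $V_c(\bP)>5\pi$. So we assume $V_c(\bP)\le5\pi$.

We first recall the argument of \cite{LY} and \cite{MR}, which excludes short tori. Choose $q$ such that $\bP^q$ has mean zero for the flat measure of $T_\tau$. The nonzero frequencies of $T_\tau$ are $(k,(l-ka)/b)$ with $(k,l)\in\Z^2\setminus\{0\}$, and $k^2+(l-ka)^2\ge1$. Hence
\[
(1+b^2)\,A(\bP^q)=\int_{T_\tau}|\p_{x_1}\bP^q|^2+b^2\,|\p_{x_2}\bP^q|^2\ge\int_{T_\tau}|\bP^q|^2=4\pi^2b\quad.
\]
For $\sqrt3/2\le b\le3/2$ this would give $V_c(\bP)\ge24\pi^2/13>5\pi$. Therefore $b>3/2$.

Theorem~\ref{th-2} now applies and provides a curve $\gamma$ with $L>\pi$. By (\ref{dom}) and theorem~\ref{th-3},
\be\label{final}
V_c(\bP)\ge\frac{8\pi^2}{3\sqrt3}+2\pi\,e^{-4L}\quad.
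\ee
To bound $L$, cut $\gamma$ into at most $1+\frac12\sqrt{6\pi bL}$ arcs of hyperbolic length at most $2$. Taking for $q$ in (\ref{dom}) the midpoint of such an arc, we see that its parameter interval has length at most $\frac52\cosh^21<6$. So
\[
L\le6+3\sqrt{6\pi bL}\le6+\frac L2+27\pi b\ ,
\]
whence $L\le180\,b$. Thus (\ref{final}) gives (\ref{main}) with $C=720$.

The inclusion $S^3\subset S^n$ does not change the conformal volume of an immersion, because replacing $q$ by its orthogonal projection onto $\Hy^4$ does not increase $\langle q,(1,x)\rangle$ for $x\in S^3$. Hence $V_c(n,\tau)\le V_c(3,\tau)$, and (\ref{limit}) follows from (\ref{main}) and lemma~\ref{lm-tube}.\hfill$\Box$

\appendix
\section{Appendix}

\subsection{The flux through a quasiconformal loop.}

\begin{Lma}\label{lm-flux}
Let $\bP$ be a weak immersion of $T_\tau$. There is a function $\xi(Z,q,t)\in T_q\Hy$, defined for admissible $Z$, which is $2\pi$-periodic in $t$ and continuous in $(Z,q,t)$, the maps $Z$ being given the topology of uniform convergence, and which has the following properties. For each $Z$, (\ref{flux}) holds for all $q$ when $t$ is outside a null set. Moreover (\ref{osc}) holds.\hfill$\Box$
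\end{Lma}
\noindent{\bf Proof of lemma~\ref{lm-flux}.} We work on the cylinder $\C/2\pi\Z$. Let $\vartheta$ be the second component of $Z^{-1}$. Fix a smooth function $\rho$ equal to $1$ near the lower end of the cylinder and to $0$ near the upper end, and define
\be\label{defxi}
2\pi\,\xi(Z,q,t):=\int\big({\bf 1}_{\{\vartheta<t\}}-\rho\big)\,\Delta\bP^q-\nabla\rho\cdot\nabla\bP^q\quad.
\ee
The level sets of $\vartheta$ have measure zero, and $\vartheta$ depends continuously on $Z$. So $\xi$ is continuous, by dominated convergence.

Replace ${\bf 1}_{\{\vartheta<t\}}$ in (\ref{defxi}) by $g(\vartheta)\in W^{1,2}_{loc}$, where $g$ goes linearly from $1$ to $0$ on $[t,t+\ep]$ and is constant on both sides. We integrate by parts, use that $\nabla\vartheta\circ Z$ is $iZ_\theta$ divided by the Jacobian of $Z$, and change variables. The right hand side becomes
\[
-\int\nabla g(\vartheta)\cdot\nabla\bP^q=\frac1\ep\int_t^{t+\ep}\int_0^{2\pi}d\bP^q(i\,Z_\theta)\ d\theta\,dt'\quad.
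\]
Letting $\ep\to0$ gives (\ref{flux}) for almost every $t$, first for a countable dense set of points $q$ and then for all $q$ by continuity. The periodicity follows.

For $|t-t'|\le2\pi$, (\ref{defxi}) gives
\[
2\pi\,|\xi(Z,q,t)-\xi(Z,q,t')|\le\int_{T_\tau}|\Delta\bP^q|\le2\int_{T_\tau}(1+|\vec H_q|^2)\ dvol_{\bP^q}\ ,
\]
where $\vec H_q$ is the mean curvature vector of $\bP^q$ in the sphere. The last integral is the Willmore energy. It does not depend on $q$, since its density differs from that of $\bP$ by $\Delta\log\langle q,(1,\bP)\rangle$. This proves (\ref{osc}).\hfill$\Box$

\subsection{Two inequalities of Hardy type.}

\begin{Lma}\label{lm-hardy}
Let $\lambda$, $\mu$ be given by (\ref{coeff}) and let $\varphi:=(3-\sigma^2)/(\sigma N)$. If $R\ge2$ and $f$ is Lipschitz on $[0,R]$ with $f(0)=0$, then
\[
\int_0^R\big(f'^2-\mu f^2\big)\ge\varphi(R)f(R)^2\ ,\qquad\int_0^R\Big(f'^2-\mu f^2+\frac32\lambda f^2\Big)\ge\varphi(R)f(R)^2\quad.
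\]
\hfill$\Box$
\end{Lma}
\noindent{\bf Proof of lemma~\ref{lm-hardy}.} If $\psi$ is locally Lipschitz on $(0,R]$, with $\psi=O(\sigma^{-1})$ and $\psi'=O(\sigma^{-2})$, then
\[
\int_0^R\big(f'^2+(\psi'+\psi^2)f^2\big)-\psi(R)f(R)^2=\int_0^R(f'-\psi f)^2\ge0\quad.
\]
The function $\varphi$ is the logarithmic derivative of $\sigma/N$, so $\varphi'+\varphi^2=-\mu$. The choice $\psi=\varphi$ gives the first inequality. For the second we take
\[
\psi:=\varphi-k\ ,\qquad k:=\frac35\ \frac{\sigma\,\max\{4-\sigma^2,0\}}{N}\quad.
\]
Since $k(R)=0$, it suffices to check that
\[
\Pi:=50\,N^2\Big(k'+2\varphi k-k^2+\frac32\lambda\Big)\ge0\quad.
\]
Write $s:=\sigma^2$. Then $N^2\lambda$ equals $(s-1)(3s+13)$ for $s\le1$ and $(s-1)(s+7)$ for $s\ge1$. For $s>4$ we have $k=0$ and $\lambda>0$. For $s<4$,
\[
\Pi=30\,(36-27s+s^2)-18\,s\,(4-s)^2+75\,N^2\lambda\quad.
\]
For $0\le s\le1$ this is
\[
105-348s+399s^2-18s^3\ \ge\ 105-348s+381s^2\quad.
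\]
For $s=1+r$ with $0\le r\le3$ it is
\[
138-204r+195r^2-18r^3\ \ge\ 138-204r+141r^2\quad.
\]
Both quadratic polynomials have negative discriminant, so $\Pi>0$.\hfill$\Box$

\end{document}
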